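# Carleson's Theorem Along Cantor Measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a missing-digit Cantor measure, and let $K$ be a Calderón–Zygmund kernel of matching dimension. We prove that the Carleson operator
$$\sup_{\lambda\in\mathbb R}\Big|\int f(x-t)e^{2\pi i\lambda t}K(t)\,d\mu(t)\Big|$$
is bounded on $L^p(\mathbb R)$ for all $1<p<\infty$, together with its maximal truncations and its analogue along integer Cantor sets. These measures have no Fourier decay, and the supremum cannot be replaced by any finite variation in $\lambda$. We also exhibit even, singular Riesz products of full dimension for which the variational estimate holds whenever $r>2$ and $r'<p<\infty$. Together these results answer a problem of Fragkos, Krause, Miheisi and Sun.

## 1. Introduction

This paper concerns modulation invariant singular integrals whose kernels live on Lebesgue null sets. With $e(t):=e^{2\pi it}$, the operator in question is
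$$\mathcal C_\mu f(x):=\sup_{\lambda\in\mathbb R}\ \sup_{0<\rho<R}\Big|\int_{\rho<|t|<R}f(x-t)e(\lambda t)K(t)\,d\mu(t)\Big| .$$

Fix an integer $b\ge2$ and a set $\mathcal D\ni0$ of at least two digits, contained in $b$ consecutive integers. Give the digits positive probabilities $\mathsf p_d$. For $j,k\in\mathbb Z$ put
$$\nu_j:=\sum_{d\in\mathcal D}\mathsf p_d\,\delta_{db^j},\qquad \mu_k:=\mathop{*}_{j<k}\nu_j,\qquad \mu:=\lim_{k\to\infty}\mathsf p_0^{-k}\mu_k .$$
Then $\mu([-R,R])\approx R^\alpha$, where $b^\alpha=1/\mathsf p_0$. For equal weights, $\mu$ is a multiple of Hausdorff measure on an unbounded Cantor set. Our main theorem is the following.

**Theorem 1.1.** *Suppose that $K\in C^1(\mathbb R\setminus\{0\})$ satisfies*
$$|K(t)|+|tK'(t)|\le|t|^{-\alpha},\qquad \sup_{0<\rho<R}\Big|\int_{\rho<|t|<R}K\,d\mu\Big|\le1 .$$
*Then $\|\mathcal C_\mu f\|_{L^p(\mathbb R)}\le C_{p,\mu}\|f\|_{L^p(\mathbb R)}$ for every $1<p<\infty$.*

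Testing on long intervals shows that the cancellation condition is needed. Up to normalization, the theorem applies to $\operatorname{sgn}(t)|t|^{-\alpha}$ for any symmetric digit law, such as equal weights on $\{-2,0,2\}$ in base $5$. It also applies to $|t|^{-\alpha+i\tau}$, $3^{i\tau}\ne1$, on the middle-thirds set.

The digits may vary with the scale. Call a probability measure $\nu_j$ on $b^j\{-M,\dots,M\}$ *admissible* if its atoms have mass at least $1/M$ and their differences generate $b^j\mathbb Z$.

**Theorem 1.2.** *Let $\nu_j$, $j\in\mathbb Z$, be admissible, and let $\mu_k:=*_{j<k}\nu_j$. Let $0<\beta\le1$ and $\|\psi_k\|_{C^\beta(\mathbb R)}\le1$. Suppose that the sums of $\int\psi_k(b^{-k}t)\,d\mu_k(t)$ over finite intervals $\mathcal K\subset\mathbb Z$ are bounded by $1$. Then for $1<p<\infty$,*
$$\Big\|\sup_{\lambda,\mathcal K}\Big|\sum_{k\in\mathcal K}\int f(x-t)e(\lambda t)\psi_k(b^{-k}t)\,d\mu_k(t)\Big|\Big\|_{L^p(\mathbb R)}\le C_{p,b,M,\beta}\|f\|_{L^p(\mathbb R)} .$$
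*The same holds on $\ell^p(\mathbb Z)$ if $j$ and $k$ are restricted to be non-negative.*

Our last result concerns the $r$-variation $\mathcal V^r(a_\lambda):=\sup_{\lambda_0<\lambda_1<\cdots}(\sum_i|a_{\lambda_i}-a_{\lambda_{i-1}}|^r)^{1/r}$.

**Theorem 1.3.** (a) *If the measure in Theorem 1.1 is singular and $K\mu\neq0$, then there is $f\in C_c^\infty$ such that $\mathcal V^r\big(\int f(x-t)e(\lambda t)K(t)\,d\mu(t)\big)=\infty$ on an open set, for all $r<\infty$.*

(b) *Let $|a_j|\le1$, $a_j\to0$ and $\sum a_j^2=\infty$. The Riesz product*
$$dm(t):=\prod_{j\ge1}\big(1+a_j\cos(2\pi3^j\Phi(t))\big)\,dt,\qquad\Phi(t):=t^3-t^{-1},$$
*is even, singular, and of Hausdorff dimension one. For $2<r<\infty$, $r'<p<\infty$ and Schwartz $f$,*
$$\Big\|\mathcal V^r\Big(\mathrm{p.v.}\!\int f(x-t)e(\lambda t)\frac{dm(t)}t\Big)\Big\|_{L^p(\mathbb R)}\le C_{p,r,m}\|f\|_{L^p(\mathbb R)} .$$

### 1.1. History

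For Lebesgue measure and $K(t)=1/t$, Theorem 1.1 is due to Carleson [C] and Hunt [H]. Oberlin, Seeger, Tao, Thiele and Wright [OSTTW] strengthened it as follows.

**Theorem 1.4.** *If $r>2$ and $r'<p<\infty$, then $f\mapsto\mathcal V^r\big(\mathrm{p.v.}\int f(x-t)e(\lambda t)\,dt/t\big)$ is bounded on $L^p(\mathbb R)$.*

Pierce and Yung [PY], Becker [Be], and Hsu and Lie [HL] studied Carleson operators along paraboloids, where curvature supplies Fourier decay. The theory on doubling metric spaces [B+] addresses a different question, since there the operator acts on $L^p(\mu)$.

Fragkos, Krause, Miheisi and Sun [FKMS] proved maximal and variational Carleson theorems along the primes, and observed that no Euclidean counterpart was known. Their Problem 2 asks for natural singular measures for which the variational operator is bounded on $L^p(\mathbb R)$, even for $p=2$. We use the convolution form in which their introduction describes this operator. They suggest even, full-dimensional measures. A singular measure on the line cannot be both full-dimensional and Ahlfors–David regular. Theorem 1.1 covers regular measures, for which $r=\infty$ is the only possible exponent. Theorem 1.3(b) covers full-dimensional ones, in the range of Theorem 1.4. The latter is much the easier result, because $m$ resembles Lebesgue measure at very large and very small scales.

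For Cantor measures, the closest earlier work has no modulation. Bourgain [Bo] proved an $L^2$ maximal inequality for two digits. Brokering Pinilla, Iosevich and Krause [BIK] treated general digit sets and proved pointwise convergence for $p\ge2$. Our martingale representation, splitting of digit positions into residue classes, and correction of first moments all have counterparts in [BIK].

### 1.2. Proof Strategy

The difficulty is that $\widehat{\mu_k}$ does not decay. It is large at every frequency with few non-zero digits, wherever those digits are placed. Two frequencies should therefore count as close when they differ in few digits. This is a Hamming-type metric, and its balls are neither doubling nor of bounded entropy.

We follow Fefferman's organization by density and forests [F] in this metric. As in the work along the primes [FKMS, FKLMS], a single scale arithmetic gain is kept separate from the analysis across scales. There are three further ingredients. A random change of the digit laws removes the supremum over a Hamming ball of radius $A$ at polynomial cost in $A$. Hypercontractivity gives the single scale gain, and a localized Christ–Kiselev decomposition [CK] carries it across scales. Finally, a clustering argument in the spirit of sparse covers [AP] replaces doubling.

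The paper is arranged as follows:

- Section 2 contains notation and elementary lemmas;
- Section 3 reduces the key Proposition 3.1 to two estimates for forests;
- Section 4 proves vector-valued bounds without modulation, and the first forest estimate;
- Sections 5 and 6 prove the second forest estimate;
- Section 7 proves Theorems 1.1 and 1.2 by interpolation; and
- Section 8 proves Theorem 1.3.

## 2. Preliminaries

### 2.1. General Notation

In Sections 2–6 we work on $\mathbb Z$, with $\mu_k:=\nu_0*\cdots*\nu_{k-1}$ and $\mu_0:=\delta_0$. We may assume $M\ge b$. Convolution is written by juxtaposition. For a measure $\sigma$ put $\tilde\sigma(y):=\sigma(-y)$ and $\sigma^\xi(y):=e(\xi y)\sigma(y)$, and call $\sigma(\mathbb Z)$ its *mass*. Note that
$$\sigma^\lambda f(x)=e(\lambda'x)\,\sigma^{\lambda-\lambda'}\big(e(-\lambda'\cdot)f\big)(x).\tag{2.1}$$

Let $I_k(x)$ be the $b$-adic interval of length $b^k$ containing $x$. We write $\langle g\rangle_{p,I}$ for the normalized $\ell^p$ average over $I$, and $\|h\|_U$ for the $\ell^2(U)$ norm. The letter $\mathcal K$ denotes a finite interval of scales. With $\|\cdot\|$ the distance to $\mathbb Z$, set
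$$|\xi|_k:=\sum_{0\le j<k}\|b^j\xi\|,\qquad D_k:=\delta_{b^k}-\delta_0 .$$
For $s\ge1$, let $\mathcal B^s_k$ be the set of complex measures on $b^k\mathbb Z\cap[-Mb^{k+s},Mb^{k+s}]$ of total variation at most one.

### 2.2. Asymptotic Notation

The constants $C,c>0$, and those implicit in $\lesssim$, may depend on $b$ and $M$. Other dependence is shown by subscripts.

### 2.3. Digit Expansions

We say that $\nu_j$ has *gap* $\gamma\in(0,1]$ if $|\widehat{\nu_j}(\xi)|\le1-\gamma\|b^j\xi\|^2$. Admissible laws have gap $c$, by Bézout's identity.

**Lemma 2.1.** *For $i\in\{0,1,2\}$ and $u\le v$,*
$$\sum_{u\le j<v}\|b^j\xi\|\lesssim1+\sum_{u\le j<v,\ j\equiv i\ (3)}\|b^j\xi\|^2 .$$
*Hence $|\widehat{\mu_k}(\xi)|\lesssim e^{-c\gamma|\xi|_k}$ as soon as the laws with $j\equiv i\pmod 3$ have gap $\gamma$.*

*Proof.* Since $\|b^{j+1}\xi\|\le b\|b^j\xi\|$, it suffices to sum over $j\equiv i$. Along this progression, a term of size at most $1/(2b^3)$ is multiplied by exactly $b^3$ at the next step. So a maximal run of such terms has sum $O(1)$, and every run but the last is followed by a term exceeding $1/(2b^3)$. ∎

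**Lemma 2.2.** *Let $\eta\in\mathcal B^s_k$ have mass zero. Then*

(a) *$\eta=\sum_{j=0}^sD_{k+j}\beta_j$ with $\beta_j\in C\mathcal B_k^s$;*

(b) *$\eta=\sum_{j,j'\ge0}D_{k+j}D_{k+j'}\beta_{j,j'}$ with $\beta_{j,j'}\in Cb^{s-s'}\mathcal B_k^{s'}$, where $s':=\max(s,j,j')$.*

*Proof.* For (a), telescope each $\delta_y-\delta_0$ along the base $b$ expansion of $|y|$. For (b), apply (a) to $\beta_j-\beta_j(\mathbb Z)\delta_0$. This leaves bounded multiples of $D_{k+j}$, $j\le s$. Since $(z-1)^2$ divides $(z-1)-(z^b-1)/b$, we have $D_u=b^{-1}D_{u+1}+D_u^2q_u$, with $q_u$ a bounded measure on $b^u\{0,\dots,b-2\}$. Iterate this identity. ∎

### 2.4. Single Scale Estimates

The next lemma moves a modulation from a measure onto a scalar coefficient.

**Lemma 2.3.** *Let $\nu_j$ be admissible, $A\ge2$ and $S\subset\mathbb Z_{\ge0}$. Let $\omega_j$ be independent with laws $\nu_j$, and put $\rho_j:=(1-A^{-1})\delta_{\omega_j}+A^{-1}\nu_j$. Then $\rho_j$ has gap $c/A$, and there are random scalars $\zeta_k(\xi)$ with*
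$$\prod_{j\in S,\,j<k}\nu_j^\xi=\mathbb E\Big[\zeta_k(\xi)\prod_{j\in S,\,j<k}\rho_j\Big].$$
*If $|\xi|_{k'}\le A$, then $\max_{k\le k'}|\zeta_k(\xi)|\lesssim1$ and $\sum_{k<k'}|\zeta_{k+1}(\xi)-\zeta_k(\xi)|\lesssim A$.*

*Proof.* Put $z_j:=e(\xi\omega_j)+(A-1)^{-1}\big(e(\xi\omega_j)-\mathbb Ee(\xi\omega_j)\big)$. A direct computation gives $\mathbb E[z_j\rho_j]=\nu_j^\xi$. Moreover $|z_j|\le1+C\|b^j\xi\|/A$ and $|z_j-1|\lesssim\|b^j\xi\|$. Take $\zeta_k:=\prod_{j\in S,j<k}z_j$. ∎

We also need a uniform discrete form of the $L^p$-improving property of Cantor measures [Ob, Ch].

**Lemma 2.4.** *Suppose that $|\hat\sigma(\xi)|\lesssim e^{-c|\xi|_k}$. There is $p<2$, depending only on $b$ and $c$, such that $\|\sigma h\|_2\lesssim|I|^{1/2}\langle h\rangle_{p,I}$ for $h$ supported in a $b$-adic interval $I$ of length $b^k$.*

*Proof.* Let $E_j$ average over the $j$th base $b$ digit of $x$, and put $\Delta_j:=1-E_j$. For small $\gamma>0$ let $N:=\prod_{j<k}(E_j+(1+\gamma)^{-1/2}\Delta_j)$. Hypercontractivity on products of $b$-point spaces [OD, Chapter 10] gives $p=p(b,\gamma)<2$ with $\langle Nh\rangle_{2,I}\le\langle h\rangle_{p,I}$. By duality it suffices to bound $N^{-1}\sigma^*$ on $\ell^2$.

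Write $\Delta_S$ and $D_S$ for products over $j\in S$. Changing the $j$th digit is a translation by $y_jb^j$ with $|y_j|<b$. Therefore
$$|\Delta_Sv|^2\le b^{-|S|}\sum_{y\in(-b,b)^S}\Big|\prod_{j\in S}(\delta_0-\delta_{y_jb^j})v\Big|^2,$$
and so $\|\Delta_Sv\|_2^2\le(2b^2)^{|S|}\|D_Sv\|_2^2$. It follows that
$$\|N^{-1}v\|_2^2=\sum_{S\subset[0,k)}\gamma^{|S|}\|\Delta_Sv\|_2^2\le\int_{\mathbb T}e^{C\gamma|\xi|_k}|\hat v(\xi)|^2\,d\xi .$$
Take $v=\sigma^*g$ and $\gamma$ small. ∎

## 3. Reductions and Approach

Theorems 1.1 and 1.2 will be deduced from the following estimate.

**Proposition 3.1.** *Let $\nu_j$ be admissible, $0\le j_1,j_2\le s$, and $\eta_k=D_{k+j_1}D_{k+j_2}\beta_k$ with $\eta_k,\beta_k\in\mathcal B_k^s$. For $1<p<\infty$ and $\epsilon>0$,*
$$\Big\|\sup_{\lambda,\mathcal K}\Big|\sum_{k\in\mathcal K}(\eta_k\mu_k)^\lambda f\Big|\Big\|_p\lesssim_{p,\epsilon}2^{\epsilon s}\|f\|_p .$$

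Put $L:=4Mb^s$, so that $\eta_k\mu_k$ is supported in $[-Lb^k,Lb^k]$. Fix a finite set $G\subset\mathbb Z$, frequencies $\lambda(x)$, and intervals $\mathcal K(x)\subset[0,k_{\max}]$ for $x\in G$. Let
$$Tf(x):=\sum_{k\in\mathcal K(x)}(\eta_k\mu_k)^{\lambda(x)}f(x),\qquad x\in G.$$

A *node* is a pair $(x,k)$ with $x\in G$ and $0\le k\le k_{\max}$. We write $(x,k)\prec_R(x',k')$ if
$$k\le k',\qquad|x-x'|\le RLb^{k'},\qquad|\lambda(x)-\lambda(x')|_k\le R .$$
This relation persists when $k$ decreases, and $P\prec_RP'\prec_{R'}P''$ implies $P\prec_{R+R'}P''$. For a node $Q=(x_Q,k_Q)$, put $\lambda_Q:=\lambda(x_Q)$. Its *$R$-shadow* is $\{y:|y-x_Q|\le RLb^{k_Q}\}$.

The *$n$-witnesses* of $(x,k)$ are the $x'\in G\cap I_k(x)$ with $|\lambda(x')-\lambda(x)|_k\le n$. The node is *$n$-heavy* if it has more than $2^{-n}b^k$ of them. The *level* of a node $P$ is the least $n$ such that $P\prec_nP'$ for some $n$-heavy $P'$. Levels are finite, positive, and non-decreasing in $k$. Thus $T=\sum_{n\ge1}T_n$, where $T_n$ retains at each $x$ the interval of scales of level $n$.

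Fix $n$. Let $C_0$ be a large constant depending on $b,M$, and let $A\ge C_0(n+s)$. An *$A$-forest* $\mathcal F$ consists of a family $\mathcal C$ of nodes, disjoint sets $E_Q\subset G$ for $Q\in\mathcal C$, and non-empty intervals $\mathcal K'(x)=[k^-(x),k^+(x)]$. We require, for $x\in E_Q$ and $k\in\mathcal K'(x)$, that

- **(F1)** $(x,k)$ has level $n$, and $(x,k)\prec_AQ$;
- **(F2)** $x$ lies in at most $e^A$ of the $A^3$-shadows of members of $\mathcal C$.

The forest has *multiplicity* $B\ge1$ if in addition

- **(F3)** $(x,k)\prec_{A^3}Q'$ for at most $B$ nodes $Q'\in\mathcal C$.

The operator $T_{\mathcal F}$ is defined like $T$, with $\mathcal K'(x)$ in place of $\mathcal K(x)$, and vanishes off $\bigcup E_Q$.

**Lemma 3.2.** *Let $0<\epsilon<1$. There is a set $\Omega_n$ with $|\Omega_n|\le2^{-n-1}|G|$ such that $\mathbf 1_{G\setminus\Omega_n}T_n$ is both*

(a) *the operator of a $C_0(n+s)$-forest; and*

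(b) *a sum of $O_\epsilon(1)$ operators of $A$-forests with $A\lesssim_\epsilon(n+s)^{C_\epsilon}$ and multiplicity $O_\epsilon(2^{\epsilon(n+s)})$.*

*Proof.* Run through the $n$-heavy nodes in order of decreasing scale. Keep a node if its witnesses are disjoint from those of the nodes already kept. The resulting family $\mathcal C_0$ has $\sum_{Q\in\mathcal C_0}b^{k_Q}\le2^n|G|$. Every $n$-heavy node is $\prec_{2n}$ a member of $\mathcal C_0$, so every node of level $n$ is $\prec_{3n}$ a member.

Put $A_0:=C_0(n+s)$ and $A_{r+1}:=2A_r^3$. Choose $r_0$ with $2^{\epsilon r_0}\ge8b$, and let $B:=C_12^{\epsilon(n+s)}$. Given $\mathcal C_r$, call a node *crowded* if it is $\prec_{A_r^3}$ more than $B$ members of $\mathcal C_r$. Run through the crowded nodes in order of decreasing scale, and keep each one that is not $\prec_{A_{r+1}}$ a node already kept. This defines $\mathcal C_{r+1}$.

Fix $Q\in\mathcal C_r$. Two kept nodes that are both $\prec_{A_r^3}Q$ have frequencies within $A_{r+1}$ at the smaller scale. Their $A_r^3$-shadows must therefore be disjoint, as real intervals. These shadows lie in the $2A_r^3$-shadow of $Q$. Summing over $Q$ gives
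$$B\sum_{P\in\mathcal C_{r+1}}b^{k_P}\le2\sum_{Q\in\mathcal C_r}b^{k_Q}.$$

Let $\Omega_n$ consist of the $A_{r_0}$-shadows of $\mathcal C_{r_0}$, together with the points lying in more than $e^{A_r}$ of the $A_r^3$-shadows of $\mathcal C_r$ for some $r<r_0$. Then
$$|\Omega_n|\le3L2^n|G|\Big(A_{r_0}(2/B)^{r_0}+\sum_{r<r_0}A_r^3e^{-A_r}\Big)\le2^{-n-1}|G|,$$
if first $C_0$ and then $C_1=C_1(\epsilon)$ are large.

For (a), assign each $x\notin\Omega_n$ to some $Q\in\mathcal C_0$ that dominates its top node of level $n$ in $\mathcal K(x)$.

For (b), define the *rank* of a node of level $n$ as the largest $r\le r_0$ for which it is $\prec_{A_r}$ a member of $\mathcal C_r$. If $x\notin\Omega_n$, the rank $r$ is less than $r_0$, and the node is not crowded for $\mathcal C_r$. Rank is monotone in $k$, so the scales of rank $r$ form an interval. Assign $x$ to a member of $\mathcal C_r$ that dominates the top node of this interval. This gives one $A_r$-forest of multiplicity $B$ for each $r$. ∎

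Sections 4–6 prove the following two bounds.

**Proposition 3.3.** *For an $A$-forest and $1<p,q<\infty$,*
$$\|T_{\mathcal F}\|_{\ell^p\to\ell^p}\lesssim_{p,q}A^{C_{p,q}}e^{A/q}.\tag{3.1}$$
*If the forest has multiplicity $B$, then*
$$\|T_{\mathcal F}\|_{\ell^2\to\ell^2}\lesssim A^CB^{1/2}2^{-cn}.\tag{3.2}$$

For $x\in E_Q$ we write $\xi=\xi(x):=\lambda(x)-\lambda_Q$ and $F_Q:=e(-\lambda_Q\cdot)f$. By (2.1),
$$|T_{\mathcal F}f(x)|=\Big|\sum_{k\in\mathcal K'(x)}\eta_k^\xi\mu_k^\xi F_Q(x)\Big|,\qquad|\xi|_{k^+(x)}\le A .\tag{3.3}$$
Put $\tau_k(x):=\mathbf 1_{\mathcal K'(x)}(k)\sum_{j=0}^s\|b^{k+j}\xi\|$. Then
$$|e(\xi y)-1|\lesssim\tau_k(x)\quad\text{for }y\in\operatorname{supp}\eta_k,\ k\in\mathcal K'(x),\qquad\sum_k\tau_k(x)\lesssim A^2.\tag{3.4}$$

## 4. Analysis Without Modulation

Let $X:=\ell^p(\mathbb Z;\ell^q)$ with $1<p,q<\infty$. Suprema and square functions are taken coordinatewise. All index sets may be assumed finite.

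**Proposition 4.1.** *Let $\nu_j$ be probability measures on $b^j\{-M,\dots,M\}$ with gap $\gamma$. Let $\eta_k,\beta_k\in\mathcal B_k^s$, where $\eta_k$ has mass zero. Then*
$$\Big\|\sup_{\mathcal K}\Big|\sum_{k\in\mathcal K}\eta_k\mu_kf\Big|\Big\|_X+\Big\|\sup_k|\beta_k\mu_kf|\Big\|_X\lesssim_{p,q}(s/\gamma)^{C_{p,q}}\|f\|_X .$$

We use two standard martingale inequalities in $L^p(X)$; see [RdF, HNVW]. The maximal function of a martingale is bounded in norm by its square function. Also, $\|(\sum_k|\mathbb E_kH_k|^2)^{1/2}\|\lesssim_{p,q}\|(\sum_k|H_k|^2)^{1/2}\|$ for the conditional expectations $\mathbb E_k$ of a filtration.

For $0<t\le1/2$, let $\epsilon_j$ be independent Bernoulli variables with mean $t$. Let $Q_k$ be the law of $S_k:=\sum_{j<k}\epsilon_jb^j$, and put $P_k^t:=Q_k\tilde Q_k$.

**Lemma 4.2.** *The map $(h_k)\mapsto(P^t_kh_k)$ is bounded on $X(\ell^2)$, uniformly in $t$. Moreover*
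$$\Big\|\sup_{\mathcal K}\Big|\sum_{k\in\mathcal K}D_kP_k^th_k\Big|\Big\|_X\lesssim_{p,q}t^{-1}\|(h_k)\|_{X(\ell^2)},\qquad\|(D_kP^t_kf)\|_{X(\ell^2)}\lesssim_{p,q}t^{-1}\|f\|_X .$$

*Proof.* Let $S:=S_N$ with $N$ larger than all the indices, and let $\mathbb E_k$ condition on $(\epsilon_j)_{j\ge k}$. Put $H_k(x):=h_k(x+S)$. Then $P_k^th_k(y)=\mathbb E[(\mathbb E_kH_k)(y-S)]$, which proves the first claim.

The functions $m_k(x):=(\epsilon_k-t)(\tilde Q_kh_k)(x+S-S_{k+1})$ are martingale differences as $k$ decreases. They satisfy
$$|m_k|\le2\,\mathbb E_{k+1}|H_k|,\qquad\mathbb E[m_k(y-S)]=t(1-t)D_kP_k^th_k(y).$$
This gives the second claim. The third follows by duality and reflection. ∎

*Proof of Proposition 4.1.* We bootstrap as in [NSW, DR]. Let $\mathcal G$ be the set of $(1/p,1/q)\in[0,1)^2$ at which the bound for $\sup_k|\beta_k\mu_kf|$ holds for all choices of the data. This set is convex and contains $(0,0)$.

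Let $g,g'\in\mathcal G$, and put $h:=(g+(1,1)-g')/2$. By positivity, $(f_k)\mapsto(\beta_k\mu_kf_k)$ is bounded on $X(\ell^\infty)$ at $g$. By duality it is bounded on $X(\ell^1)$ at $(1,1)-g'$. Hence it is bounded on $X(\ell^2)$ at $h$. All these bounds are polynomial in $s/\gamma$. We claim that the proposition holds at $(1-\vartheta)h+\vartheta(\frac12,\frac12)$ for every $0<\vartheta\le1$.

By Lemma 2.2(b), it suffices for the first bound to treat $D_{k+j}D_{k+j'}\beta_k\mu_k$ with $j,j'\le s$. Fix an integer $N\ge2/\vartheta$. For dyadic $t\le1/2$ put $a_t:=(1-P^t_k)^N$, and put $a_1:=1$. Since $a_t\to0$ as $t\to0$,
$$1=\sum_t(a_{2t}-a_{t/2})(1-a_t)=:\sum_tP_k^t\Psi_k^t .$$
Here $\Psi_k^t$ is a polynomial in $P_k^{t/2},P_k^t,P_k^{2t}$ of bounded degree and coefficients. Also $|\widehat{\Psi_k^t}(\xi)|\lesssim_Nt^N(1+|\xi|_k)^N$. Insert this expansion at the scales $k+j$ and $k+j'$:
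$$D_{k+j}D_{k+j'}\beta_k\mu_k=\sum_{t,t'}(D_{k+j}P^t_{k+j})\,\Lambda_k\,(D_{k+j'}P^{t'}_{k+j'}),\qquad\Lambda_k:=\Psi^t_{k+j}\Psi^{t'}_{k+j'}\beta_k\mu_k .$$

At $h$, the map $(f_k)\mapsto(\Lambda_kf_k)$ has a polynomial bound on $X(\ell^2)$, uniformly in $t,t'$. At $(\frac12,\frac12)$ its norm is $O_N((tt')^N(s/\gamma)^{2N})$, by Plancherel and Lemma 2.1. Interpolation gains $(tt')^2$, while Lemma 4.2 loses $(tt')^{-1}$. Summing in $t,t'$ proves the first bound.

For the second bound we may assume that the $\beta_k$ are probability measures. Then $\beta_l\mu_l=\beta_0+\sum_{k<l}(\beta_{k+1}\nu_k-\beta_k)\mu_k$, and the first bound applies. This proves the claim.

Consequently $\overline{\mathcal G}$ is closed under $(g,g')\mapsto(g+(1,1)-g')/2$. Iterating with $g'$ fixed shows that it is closed under $g'\mapsto(1,1)-g'$. In particular it contains $(1,1)$. By positivity, $(u,v)\in\mathcal G$ implies $(u,0)\in\mathcal G$. So $\overline{\mathcal G}$ contains $(1,0)$, and then $(0,1)$. By convexity $\mathcal G\supset(0,1)^2$. Every point of the open square now occurs as an $h$, and the claim finishes the proof. ∎

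*Proof of (3.1).* Let $W_Q$ be the union of the intervals $|y-x|\le Lb^{k^+(x)}$, $x\in E_Q$. In (3.3) we may replace $F_Q$ by $F_Q':=F_Q\mathbf 1_{W_Q}$.

Suppose that $y$ lies in several $W_Q$. Among the corresponding points $x$, take one with $k^+(x)$ least. It lies in the $(A+2)$-shadow of each of these $Q$. By (F2), the sets $W_Q$ overlap at most $e^A$ times, so $\|(F_Q')\|_X\le e^{A/q}\|f\|_p$.

Apply Lemma 2.3 to all digits, and put $\pi_k:=\rho_0\cdots\rho_{k-1}$. Summation by parts and (3.4) give, on $E_Q$,
$$|T_{\mathcal F}f|\lesssim A^2\,\mathbb E\Big[\sup_{\mathcal K}\Big|\sum_{k\in\mathcal K}\eta_k\pi_kF_Q'\Big|+\sup_k|\eta_k|\pi_k|F'_Q|\Big].$$
The right side no longer involves $\lambda(x)$. Take the $\ell^q$ norm in $Q$, and apply Proposition 4.1 with $\gamma=c/A$. ∎

## 5. The Gain From Low Density

We now apply Lemma 2.3 only to the positions $j\equiv0\pmod3$. For these, put $\kappa_j:=\delta_0$. For the other positions put $\kappa_j:=\nu_j$ and $\rho_j:=\delta_0$. Then
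$$\mu_k^\xi=\mathbb E\big[\zeta_k(\xi)\chi_k^\xi\pi_k\big],\qquad\chi_k:=\kappa_0\cdots\kappa_{k-1},\quad\pi_k:=\rho_0\cdots\rho_{k-1}.\tag{5.1}$$
The factor $\chi_k^\xi$ will produce the gain. The factor $\pi_k$ will produce orthogonality in Section 6.

Fix $Q\in\mathcal C$. Let $x\in E_Q$ and $k^-(x)\le l\le k_Q$. A *source at $(x,l)$* is a sequence $\theta=(\theta_j)$ in $\mathbb T$ with
$$\theta_j=b^j\xi(x)\quad(j<l-1),\qquad\theta_j=0\quad(j\ge l).$$
The entry $\theta_{l-1}$ is arbitrary. Define $\chi_k^\theta$ as $\chi_k$, but with the atom of $\kappa_j$ at $db^j$ multiplied by $e(\theta_jd)$. Put $|\theta|:=\sum_j\|\theta_j\|$.

In the next two lemmas, $I$ is a $b$-adic interval of length $b^k$ and $E\subset I\cap E_Q$. Each $x\in E$ carries one source $\theta(x)$ at $(x,l(x))$, with $l(x)\le k$. The first lemma adapts Fefferman's antichain argument.

**Lemma 5.1.** *For $x_0\in E$, the set $E_0:=\{x\in E:|\theta(x)-\theta(x_0)|\le(n-2)/2\}$ has $|E_0|\lesssim2^{-n}|I|$.*

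*Proof.* We may assume $n\ge3$. For $x,x'\in E_0$ we have $|\lambda(x)-\lambda(x')|_{\min(l(x),l(x'))}\le n-1$.

Call a $b$-adic interval $J\subset I$ *occupied* if $J\supset I_{l(x)}(x)$ for some $x\in E_0$. If $J$ is occupied and $|J|=b^j$, put $E_J:=\{x'\in E_0\cap J:l(x')\ge j\}$. We claim that $|E_J|\le2^{1-n}|J|$. Otherwise $(x',j)$ is $(n-1)$-heavy for $x'\in E_J$, and $(x,l(x))\prec_{n-1}(x',j)$. This is impossible, since $(x,l(x))$ has level at least $n$.

Each $x'\in E_0$ lies in a smallest occupied interval $J$, and $x'\in E_J$. By the claim, $J$ is not a singleton. So $x'$ lies in a maximal unoccupied interval $J'$, a child of $J$. These intervals $J'$ are disjoint, and $E_0\cap J'\subset E_J$. Hence $|E_0|\le b2^{1-n}|I|$. ∎

**Lemma 5.2.** *There is $p_0<2$, depending only on $b$ and $M$, such that for $g$ supported in $E$,*
$$\Big\|\sum_xg(x)\chi_k^{\theta(x)}(x-\cdot)\Big\|_2\lesssim2^{-cn}|I|^{1/2}\langle g\rangle_{p_0,I}.$$

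*Proof.* Let $Y$ be the function on the left. Let $\chi''$ be the product of the $\nu_j$ with $j<k$ and $j\equiv2\pmod 3$. Apply Cauchy–Schwarz in the digits with $j\equiv1$, translate, and expand the square. This gives
$$\|Y\|_2^2\le\sum_{z,x,x'}\chi''(x-z)\chi''(x'-z)|g(x)g(x')|\prod_{j<k,\ j\equiv1}\big(1-c\|\theta_j(x)-\theta_j(x')\|^2\big).$$

For a small constant $\delta$, let $\phi(a):=(1+\delta\cos2\pi a)/(1+\delta^2/2)^{1/2}$. Then $\phi\ge0$, $\|\phi\|_{L^2(\mathbb T)}=1$, and
$$1-c\|u\|^2\le\int_{\mathbb T}\phi(a+u)\phi(a)\,da\le1-c'\|u\|^2 .$$
Put $\phi_a(x):=\prod_{j<k,j\equiv1}\phi(a_j+\theta_j(x))$, with the $a_j$ independent and uniform. The product in the bound for $\|Y\|_2^2$ is then at most $\Xi(x,x'):=\mathbb E_a\phi_a(x)\phi_a(x')\le 1$. Lemmas 2.1 and 2.4 give $p<2$ with
$$\|Y\|_2^2\le\mathbb E_a\|\tilde\chi''(|g|\phi_a)\|_2^2\lesssim|I|\,\mathbb E_a\langle g\phi_a\rangle_{p,I}^2 .\tag{5.2}$$

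Apart from two entries, $\theta(x)-\theta(x')$ has the form $(b^j\xi')$ on each of at most two intervals, and vanishes elsewhere. Lemma 2.1 therefore gives $\Xi(x,x')\lesssim e^{-c|\theta(x)-\theta(x')|}$. By Lemma 5.1, $\sum_{x,x'\in E}\Xi(x,x')\lesssim2^{-cn}|I|^2$.

Fix $p<p_0<2$. Hölder's inequality on $I\times I$ and Minkowski's inequality give, respectively,
$$\mathbb E_a\langle g\phi_a\rangle_{1,I}^2=|I|^{-2}\sum_{x,x'}|g(x)g(x')|\,\Xi(x,x')\lesssim2^{-cn}\langle g\rangle_{p_0,I}^2,\qquad\mathbb E_a\langle g\phi_a\rangle_{p_0,I}^2\le\langle g\rangle_{p_0,I}^2 .$$
Interpolate these bounds and insert the result in (5.2). ∎

We now carry this gain across all scales.

**Proposition 5.3.** *Attach coefficients $g(x,l,\theta)$ to finitely many sources, with $\sum_{l,\theta}|g(x,l,\theta)|\le g^*(x)$. Put*
$$Y_k:=\sum_{x}\sum_{l\le k}\sum_\theta g(x,l,\theta)\chi_k^\theta(x-\cdot).$$
*Then for every $j\ge0$,*
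$$\sup_k\|Y_k\|_2^2+\sum_k\|D_{k+j}Y_k\|_2^2\lesssim(1+j)^22^{-cn}\|g^*\|_2^2 .$$

*Proof.* By convexity we may assume that each $x$ in a set $E$ carries one source, at $(x,l(x))$, with coefficient $g(x)$. Write $Y_k=\tilde\kappa_{k-1}Y_{k-1}+Z_k$, where $Z_k$ collects the sources with $l(x)=k$. Lemma 5.2 and bounded overlap give
$$\sup_k\|Y_k\|_2^2+\sum_k\|Z_k\|_2^2\lesssim2^{-cn}\|g\|_2^2 .$$
We also have
$$\|D_kY_k\|_2\le b\|D_{k-1}Y_{k-1}\|_2+2\|Z_k\|_2,\qquad\|Y_{k+1}-Y_k\|_2\lesssim\|D_kY_k\|_2+\|Z_{k+1}\|_2 .$$
By telescoping $Y_k-Y_{k+j}$, it therefore suffices to prove
$$\mathsf D(Y)^2:=\sum_{k\not\equiv0\ (3)}\|D_kY_k\|_2^2\lesssim2^{-cn}\|g\|_2^2.\tag{5.3}$$

*An energy inequality.* Consider weights $0\le u_k(x)\le v(x)\le1$ that vanish for $k<l(x)$, including $k=-1$. Suppose that $u_k(x)=u_{k-1}(x)$ unless $I_k(x)\in\mathcal S$. Suppose that $\mathcal S$ is *Carleson*, meaning that $\sum_{I\in\mathcal S,I\subset I_0}|I|\le2|I_0|$ for every $b$-adic $I_0$. Finally, suppose that for every $k$ and every $b$-adic $I$ of length $b^k$,
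$$\sum_{x\in I\cap E,\ l(x)\le k}v(x)\le\delta|I| .\tag{5.4}$$
Let $Y^u_k:=\sum_xg(x)u_k(x)\chi_k^{\theta(x)}(x-\cdot)$. We claim that
$$\mathsf D(Y^u)^2\lesssim2^{-cn}\delta^{c}\|gv^{1/2}\|_2^2 .\tag{5.5}$$

Indeed, $Y^u_k=\tilde\kappa_{k-1}Y^u_{k-1}+Z^u_k$, where $Z^u_k$ has the weights $u_k-u_{k-1}$. By the gap condition and telescoping,
$$\mathsf D(Y^u)^2\lesssim\sum_k\big(\|Y^u_k\|_2^2-\|\tilde\kappa_kY^u_k\|_2^2\big)\le2\sum_k|\langle Y^u_k,Z^u_k\rangle| .$$
The part of $Z_k^u$ coming from $I\in\mathcal S$ meets only those parts of $Y_k^u$ that come from the $O(1)$ intervals $I'$ of the same length near $I$. Apply Lemma 5.2 to both factors. Fix $p_1\in(p_0,2)$ close to $p_0$. Hölder's inequality and (5.4) give
$$\langle gv\mathbf 1_{l\le k}\rangle_{p_0,I'}\le\delta^c\langle gv^{1/2}\rangle_{p_1,I'}\lesssim\delta^c\inf_I\big(M_{\rm HL}|gv^{1/2}|^{p_1}\big)^{1/p_1},$$
where $M_{\rm HL}$ is the Hardy–Littlewood maximal operator. The Carleson embedding theorem now gives (5.5).

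*The decomposition.* Put $I_x:=I_{l(x)}(x)$. For $b$-adic $I$ define
$$a(I):=\frac{\#\{x\in E:I_x=I\}}{|I|},\qquad\Gamma(I):=\sum_{I'\supseteq I}a(I'),\qquad\Gamma^-(I):=\Gamma(I)-a(I).$$
Let $\mathsf t(x)$ be uniformly distributed in $(\Gamma^-(I_x),\Gamma(I_x))$. Then $l(x)\le k$ if and only if $\Gamma^-(I_k(x))<\mathsf t(x)$. For $y,t\ge0$,
$$\mathbf 1_{y<t}=\mathbf 1_{\lfloor y\rfloor<\lfloor t\rfloor}+\sum_{|J|\le1}\mathbf 1_{J^-}(y)\mathbf 1_{J^+}(t),$$
where $J$ runs over dyadic intervals with left and right halves $J^-$ and $J^+$. Taking expectations gives $\mathbf 1_{l(x)\le k}=u_k^*(x)+\sum_Ju^J_k(x)$, where
$$u_k^*(x):=\mathbb P\big(\lfloor\Gamma^-(I_k(x))\rfloor<\lfloor\mathsf t(x)\rfloor\big),\qquad u_k^J(x):=\mathbf 1_{J^-}(\Gamma^-(I_k(x)))\,v_J(x),$$
and $v_J(x):=\mathbb P(\mathsf t(x)\in J^+)$.

For fixed $t$, the intervals $I$ with $\Gamma^-(I)<t\le\Gamma(I)$ are pairwise disjoint. The weight $u^J$ changes only at such intervals, with $t$ an endpoint of $J^-$. So its family $\mathcal S$ is Carleson. For $I$ of length $b^k$,
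$$\sum_{x\in I\cap E,\ l(x)\le k}v_J(x)=\sum_{I'\subset I}|I'|\,\big|J^+\cap(\Gamma^-(I'),\Gamma(I'))\big|\le|I||J| ,$$
because along a chain of intervals $I'$ the ranges $(\Gamma^-(I'),\Gamma(I'))$ are disjoint. Thus (5.5) applies with $\delta=|J|$.

Fix $k$ and $|J|=2^{-m}$. Each interval of length $b^k$ contributes to only one $J$, so the functions $D_kY_k^{u^J}$ have boundedly overlapping supports. Also $\sum_{|J|=2^{-m}}v_J\le1$. Hence these $J$ together contribute $O(2^{-cn}2^{-cm}\|g\|_2)$ to $\mathsf D(Y)$, which is summable in $m$.

The weight $u^*$ changes only when $(\Gamma^-(I),\Gamma(I)]$ contains an integer. Such intervals $I\subset I_0$ have total length at most
$$\sum_{y\in I_0}\big(1+\Gamma(\{y\})-\Gamma^-(I_0)\big)=|I_0|+\sum_{I\subset I_0}a(I)|I|\le2|I_0| .$$
So (5.5) applies with $v=1$ and $\delta=1$. This proves (5.3). ∎

## 6. Orthogonality

Fix the random digits $\omega_j$ in (5.1). All the bounds below are uniform in them. For $Q\in\mathcal C$, put $h_k:=\pi_kF_Q$ and $E^k:=\{x\in E_Q:k^-(x)\le k\}$. With a large constant $C_2=C_2(b,M)$, define
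$$V_k:=\{y:\operatorname{dist}(y,E^k)\le3Lb^k\},\qquad U_k:=\{y:\operatorname{dist}(y,E^{k+2})\le C_2Lb^k\},$$
and $U_{-1}:=\emptyset$. The constant $C_0$ is taken large in terms of $C_2$. The local energy of $f$ is
$$\mathcal E_Q:=\|h_{k_Q}\|_{U_{k_Q}}^2+\sum_{k<k_Q}\sum_{y\in U_{k+1}}\mathrm{Var}_k(y),\qquad\mathrm{Var}_k:=\rho_k|h_k|^2-|h_{k+1}|^2\ge0 .$$

**Lemma 6.1.** *For $0\le j\le s$, we have $\sum_{k\le k_Q}\|D_{k+j}h_k\|_{V_k}^2\lesssim A^3\mathcal E_Q$.*

*Proof.* Suppose that $3\mid k$ and $k<k_Q$. Since $\rho_k\ge\nu_k/A$, for any two atoms $z,z'$ of $\nu_k$ we have $|h_k(y-z)-h_k(y-z')|^2\lesssim A\,\mathrm{Var}_k(y)$. The step $b^k$ is a sum of $O(1)$ differences $z-z'$. Hence $\|D_kh_k\|^2_{U_k}\lesssim A\sum_{U_{k+1}}\mathrm{Var}_k$.

If $3\nmid k$, put $k':=3\lfloor k/3\rfloor$. Then $h_k=\rho_{k'}h_{k'}$, and $D_k$ is a sum of at most $b^2$ translates of $D_{k'}$. Writing $V'_k:=\{y:\operatorname{dist}(y,E^k)\le5Lb^k\}$, and bounding the top scale directly by $\|h_{k_Q}\|_{U_{k_Q}}$, we obtain
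$$\sum_{k\le k_Q}\|D_kh_k\|^2_{V_k'}\lesssim A\mathcal E_Q .$$

Finally put $k^*:=\min(k+j,k_Q)$, and write $h_k=h_{k^*}+\sum_{k\le u<k^*}(\delta_0-\rho_u)h_u$. After applying $D_{k+j}$, the $u$th term has norm $O(\|D_uh_u\|_{V_u'})$ on $V_k$. The first term is bounded by $\|D_{k+j}h_{k+j}\|_{V'_{k+j}}$ or, for at most $s$ values of $k$, by $2\|h_{k_Q}\|_{U_{k_Q}}$. Sum the squares and use $s\le A$. ∎

**Lemma 6.2.** *If the forest has multiplicity $B$, then $\sum_{Q}\mathcal E_Q\lesssim B\|f\|_2^2$.*

*Proof.* For $a=(Q,k)$ with $k\le k_Q$, let $\partial_a:=U_{k+2}\setminus U_k$ if $k\ge1$, and $\partial_a:=U_2$ if $k=0$. Summation by parts gives
$$\mathcal E_Q=\|h_0\|^2_{U_0}+\sum_{k<k_Q}\sum_y|h_k|^2\big(\tilde\rho_k\mathbf 1_{U_{k+1}}-\mathbf 1_{U_k}\big)\le\sum_{k\le k_Q}\|\pi_k^{\lambda_Q}f\|^2_{\partial_{(Q,k)}} .$$
By duality, it suffices to show that for $\varphi_a$ supported in $\partial_a$,
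$$\Big\|\sum_av_a\Big\|_2^2\lesssim B\sum_a\|\varphi_a\|_2^2,\qquad v_a:=(\pi_k^{\lambda_Q})^*\varphi_a .$$
The $Lb^k$-neighbourhood of $\partial_a$ lies in $\partial_a^*:=U_{k+3}\setminus U_{k-1}$. For fixed $Q$, these sets overlap at most four times. Call $a=(Q,k)$ and $a'=(Q',k')$ *near* if $|\lambda_Q-\lambda_{Q'}|_{\min(k,k')}\le A^3/4$, and *far* otherwise.

Let $\mathcal A(y):=\{a:y\in\partial_a^*\}$. We claim that $|\mathcal A(y)|\le4e^A$, and that each $a\in\mathcal A(y)$ is near to at most $4B$ members of $\mathcal A(y)$.

For $a=(Q,k)\in\mathcal A(y)$ put $\bar k_a:=\min(k+5,k_Q)$. There is $x_a\in E_Q$ with $k^-(x_a)\le\bar k_a$ and $|y-x_a|\lesssim Lb^{\bar k_a}$. In any subfamily of $\mathcal A(y)$, choose a member with $\bar k$ least. Call its point $x$, and put $l:=k^-(x)$. For every $(Q',k')$ in the subfamily,
$$l\le k_{Q'},\qquad l\le k'+5,\qquad|x-x_{Q'}|\le(A+C)Lb^{k_{Q'}} .$$
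Taking the whole of $\mathcal A(y)$, (F2) gives the first claim. Taking the members near to $a$, we also have $|\lambda(x)-\lambda_{Q'}|_l\le A+2(A^3/4+5)\le A^3$. Then (F3) gives the second claim.

Since $v_a$ is supported in $\partial_a^*$, the near pairs contribute at most $4B\sum_a\|\varphi_a\|_2^2$.

Now let $a,a'$ be far, with $k'\le k$. By Lemma 2.1, the operator $\pi_{k'}^{\lambda_{Q'}}(\pi_{k'}^{\lambda_Q})^*$ has norm $O(e^{-cA^2})$ on $\ell^2$. Its kernel is supported in $[-2Mb^{k'},2Mb^{k'}]$. Let $W$ be the $2Mb^{k'}$-neighbourhood of $\partial_{a'}$, and let $\pi':=\rho_{k'}\cdots\rho_{k-1}$. Then
$$|\langle v_a,v_{a'}\rangle|\lesssim e^{-cA^2}\,\big\|\tilde\pi'|\varphi_a|\big\|_W\,\|\varphi_{a'}\|_{\partial_a^*}.$$
Since $\mathbf 1_W\le\pi_{k'}\mathbf 1_{\partial^*_{a'}}$, Jensen's inequality gives
$$\big\|\tilde\pi'|\varphi_a|\big\|_W^2\le\sum_y|\varphi_a(y)|^2\,\pi_k\mathbf 1_{\partial_{a'}^*}(y).$$
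Apply Cauchy–Schwarz over the pairs, and use $|\mathcal A(y)|\le4e^A$ in each factor. The far pairs contribute $O(e^{A-cA^2})\sum_a\|\varphi_a\|_2^2$. ∎

*Proof of (3.2).* Put $a_k(x):=\mathbf 1_{\mathcal K'(x)}(k)\zeta_k(\xi(x))$. By (3.3), (5.1), Lemma 6.2 and Cauchy–Schwarz in $Q$, it suffices to prove that
$$\Big|\sum_{x\in E_Q}g(x)\sum_ka_k(x)\,\eta_k^\xi\chi_k^\xi h_k(x)\Big|\lesssim A^C2^{-cn}\|g\|_{E_Q}\mathcal E_Q^{1/2}.\tag{6.1}$$
Below, $k\le k_Q$ and $[u,v]:=\sum_yu(y)v(y)$. We split $\eta_k^\xi=\eta_k+(\eta_k^\xi-\eta_k)$.

*The main term.* This is $\sum_k[\eta_kh_k,Y_k]$, where $Y_k:=\sum_xg(x)a_k(x)\chi_k^\xi(x-\cdot)$. With $a_{-1}:=0$,
$$a_k\chi_k^\xi=\sum_{l\le k}\Big((a_l-a_{l-1})\chi_l^\xi+a_{l-1}\chi_{l-1}^\xi(\kappa_{l-1}^\xi-\kappa_{l-1})\Big)\kappa_l\cdots\kappa_{k-1}.$$
By Fourier expansion on $\{-M,\dots,M\}$, the measure $\kappa_{l-1}^\xi-\kappa_{l-1}$ is a combination of $O(1)$ modulates of $\kappa_{l-1}$, with coefficients $O(\|b^{l-1}\xi\|)$. So $Y_k$ has the form in Proposition 5.3, with $g^*\lesssim A|g|$. Now
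$$[\eta_kh_k,Y_k]=[D_{k+j_1}h_k,\ \tilde\beta_k\tilde D_{k+j_2}Y_k],$$
and the second entry is supported in $V_k$. Lemma 6.1 and Proposition 5.3 give the required bound.

*The error term.* This is $\sum_k\sum_z\eta_k(z)[\delta_zh_k,Z_{k,z}]$, where
$$Z_{k,z}:=\sum_xg(x)a_k(x)(e(\xi z)-1)\chi_k^\xi(x-\cdot).$$
By Lemma 5.2 and (3.4), $\sum_k\max_{z\in\operatorname{supp}\eta_k}\|Z_{k,z}\|_2^2\lesssim A^42^{-cn}\|g\|_{E_Q}^2$.

Let $m_kb^k$ be the mean of $\kappa_k\rho_k$. Define $o_0:=0$ and $o_{k+1}:=(o_k-m_k)/b$, so that $|o_k|\le M$. Put $\Theta_k:=\delta_0+o_kD_k$. The measure $\delta_z-\Theta_k\in C\mathcal B_k^s$ has mass zero. By Lemmas 2.2(a) and 6.1, replacing $\delta_z$ by $\Theta_k$ costs no more than the right side of (6.1).

It remains to bound $\sum_k[\Theta_kh_k,Z_k]$, where $Z_k:=\sum_z\eta_k(z)Z_{k,z}$. Define $Y'_0:=Z_0$ and $Y'_k:=\tilde\kappa_{k-1}Y'_{k-1}+Z_k$. This sequence has the form in Proposition 5.3, with $g^*\lesssim A^2|g|$. Summation by parts gives
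$$\sum_k[\Theta_kh_k,Z_k]=[\Theta_{k_Q}h_{k_Q},Y'_{k_Q}]+\sum_{k<k_Q}[(\Theta_k-\kappa_k\rho_k\Theta_{k+1})h_k,Y'_k].$$
The first term is $O(\mathcal E_Q^{1/2}\|Y'_{k_Q}\|_2)$. By the choice of $o_k$, the measure $\Theta_k-\kappa_k\rho_k\Theta_{k+1}$ has zero mass and zero first moment. It lives on $b^k\{-M,\dots,M+b\}$, so it equals $D_k^2\beta'_k$ for a bounded measure $\beta'_k$ on the same set. The sum is therefore bounded exactly as the main term was. This proves (6.1). ∎

## 7. Proof of Theorems 1.1 and 1.2

*Proof of Proposition 3.1.* Choose $p_1\in(1,\infty)$ so that $p$ lies between $2$ and $p_1$, and $p\neq p_1$. Let $\epsilon$ be small. Lemma 3.2(a) with (3.1), for $q$ large, and Lemma 3.2(b) with (3.2) give
$$\|\mathbf 1_{G\setminus\Omega_n}T_n\|_{\ell^{p_1}\to\ell^{p_1}}\lesssim_{p_1,\epsilon}2^{\epsilon(n+s)},\qquad\|\mathbf 1_{G\setminus\Omega_n}T_n\|_{\ell^2\to\ell^2}\lesssim_\epsilon2^{\epsilon(n+s)-cn}.$$
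Here $c$ does not depend on $\epsilon$. Interpolate, and sum in $n$. The set $G':=G\setminus\bigcup_n\Omega_n$ satisfies
$$|G'|\ge|G|/2,\qquad\|\mathbf 1_{G'}Tf\|_p\lesssim_{p,\epsilon}2^{\epsilon s}\|f\|_p .$$
Take $G$ to be any finite subset of a superlevel set of the maximal operator, with a suitable linearization. This gives weak type $(p,p)$ for every $1<p<\infty$. Marcinkiewicz interpolation gives strong type. ∎

*Proof of Theorem 1.2.* We begin on $\mathbb Z$. By Lemma 2.2(b), the conclusion of Proposition 3.1 holds for all $\eta_k\in\mathcal B^s_k$ of mass zero.

Let $\omega_j$ be independent with laws $\nu_j$. For $0\le s\le k$, let $\psi_{k,s}$ be the conditional expectation of $\psi_k(b^{-k}\sum_{j<k}\omega_j)$ given $\omega_{k-s},\dots,\omega_{k-1}$. The differences $\psi_{k,s}-\psi_{k,s-1}$ have mean zero and size $O(b^{-\beta s})$. Hence
$$\psi_k(b^{-k}\cdot)\,\mu_k=\psi_{k,0}\,\mu_k+\sum_{s=1}^kb^{-\beta s}\eta^{(s)}_{k-s}\mu_{k-s},$$
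where $\eta_u^{(s)}\in C\mathcal B_u^s$ has mass zero. The terms with $s\ge1$ are summable once $2^\epsilon<b^\beta$.

The constants $\psi_{k,0}$ have bounded partial sums. Summation by parts turns their contribution into a sum of bounded multiples of $(\delta_0-\nu_k)\mu_k$, plus two boundary terms. Proposition 4.1 bounds the latter through $\sup_k\mu_k|f|$. This proves the theorem on $\mathbb Z$.

On $\mathbb R$, delete the digits with $j<-N$ and keep only $k\ge-N$. The $k$th mean changes by $O(b^{-\beta(k+N)})$, so the partial sums stay bounded. Apply the discrete result on each coset of $b^{-N}\mathbb Z$, and integrate over the cosets. For $f\in C_c(\mathbb R)$, each expression in the supremum converges pointwise as $N\to\infty$. Fatou's lemma and density complete the proof. ∎

*Proof of Theorem 1.1.* If the digit in position $k$ is positive, then all digits are at least $-(b-2)$. The sum of the digits in positions $j\le k$ is then at least $b^k/(b-1)$. The negative case is symmetric. It follows that $\mu=b^{\alpha k}\mu_k$ on $[-b^{k-1},b^{k-1}]$.

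Choose an even smooth $\varphi$, supported in $b^{-3}\le|u|\le b^{-1}$, with $\sum_k\varphi(b^{-k}t)=1$. Put $\psi_k(u):=b^{\alpha k}K(b^ku)\varphi(u)$. Then
$$K\,d\mu=\sum_k\psi_k(b^{-k}t)\,d\mu_k ,$$
and the $\psi_k$ are bounded in $C^1$. A sharp truncation differs from a partial sum by a measure dominated by $O(1)$ of the $\mu_k$. In particular the means have bounded partial sums.

After dividing $t$ by the greatest common divisor of $\mathcal D$, the laws are admissible. Theorem 1.2 bounds the partial sums. With $\psi_k=(-1)^k$, it also bounds $\sup_k\mu_k*|f|$, which controls the remaining terms. ∎

## 8. Proof of Theorem 1.3

(a) Choose $f\in C_c^\infty$ such that, for $x$ in an open set, $h(t):=f(x-t)K(t)$ vanishes near $0$ and $\int h\,d\mu\neq0$. For an integer $u\geq 1$, the character $e(ub^Nt)$ depends only on the digits in positions below $-N$. By independence and continuity,
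$$\int h(t)e(ub^Nt)\,d\mu(t)\longrightarrow\widehat{\mu_0}(-u)\int h\,d\mu\qquad(N\to\infty).$$
The reduction of $\mu_0$ modulo one is singular and has no atoms. So the numbers $\widehat{\mu_0}(-u)$, $u\ge1$, are not all zero, and by Wiener's lemma they are not all equal. Thus $\lambda\mapsto\int h(t)e(\lambda t)\,d\mu(t)$ has two distinct limit points at infinity. Its $r$-variation is infinite for every finite $r$.

(b) Let $w:=\prod_j(1+a_j\cos2\pi3^j\theta)$, a periodic measure. It is singular by Zygmund's theorem [Z, Chapter V]. Moreover,
$$\sum_{|u|\le3^N}|\hat w(u)|\le\prod_{j\le N+1}(1+|a_j|)=3^{o(N)}.\tag{8.1}$$
Hence $w(I)\le|I|^{1-o(1)}$ as $|I|\to0$. Since $\Phi$ is odd and $\Phi'>0$, the measure $m$ is even, singular, and of dimension one.

As distributions away from the origin, $dm=\sum_u\hat w(u)e(u\Phi(t))\,dt$. Theorem 1.4 handles the term $u=0$. For $u\ne0$, decompose $1/t$ smoothly into dyadic pieces on each half-line, and rescale. This gives the operators
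$$Sf(x,\lambda):=\int f(x-t)\,e\big(\lambda t+u\Phi(2^kt)\big)\psi(t)\,dt,\qquad k\in\mathbb Z,$$
with $\psi$ smooth and supported in $[\frac12,2]$ or its reflection. Put $R:=|u|2^{|k|}$.

Since $\Phi'''=6+6t^{-4}$, the third derivative of $u\Phi(2^kt)$ has constant sign and size $\gtrsim R$ on the support of $\psi$. We use the $TT^*$ argument of Stein and Wainger [SW]. Linearize $\lambda=\lambda(x)$. The kernel of $SS^*$ at $(x,x')$ is supported in $|x-x'|\le2$. It is an oscillatory integral whose phase has second derivative $\gtrsim R|x-x'|$ in absolute value. Van der Corput's lemma and Schur's test give
$$\|Sf\|_{L^2_xL^\infty_\lambda}\lesssim R^{-1/4}\|f\|_2 .$$
By Hausdorff–Young in $\lambda$, we also have $\|Sf\|_{L^p_xL^r_\lambda}\lesssim\|f\|_p$ whenever $r\ge2$ and $p\ge r'$. Interpolation gives a bound $R^{-c_{p,r}}$ whenever $2<r<\infty$ and $r'<p<\infty$.

The function $F=Sf(x,\cdot)$ has spectrum in $[-2,2]$. By Bernstein's inequality, $\mathcal V^r(F)\lesssim\|F\|_r+\|F'\|_r\lesssim\|F\|_r$. The terms with $u\neq 0$ therefore contribute at most a constant times
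$$\sum_{u\ne0}\sum_{k\in\mathbb Z}|\hat w(u)|\,(|u|2^{|k|})^{-c_{p,r}}\,\|f\|_p ,$$
and the sum is finite by (8.1). ∎
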